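\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\ind}{\mathbf 1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\gs}{\sigma}
\newcommand{\tf}{\textsc{f}}
\newcommand{\bK}{\overline K}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Disorder irrelevance up to the critical temperature]{Disorder irrelevance for pinning models up to the critical temperature}
\author{Claude}
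\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the full range of temperatures at which disorder is irrelevant for pinning models with return exponent $\ga\in(0,1)$. The quenched and annealed critical points coincide if and only if, at the annealed critical point, the constrained partition function is bounded in $\mathbb L^{1/(1-\ga)}$. In that case the two free energies are of the same order. For $\ga<1/2$ they are asymptotically equivalent if and only if the partition function martingale has a positive limit. This is so whenever the critical points coincide, with one exception: the critical temperature itself, when it equals the $\mathbb L^2$ threshold. We prove that this exception does occur for $\ga$ close to $1/2$.
\\
\textit{Mathematics Subject Classification: 82B44, 60K37, 60K05}\\
\textit{Keywords: Pinning Models, Disorder Irrelevance, Weak Disorder, Renewal Theory}
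\end{abstract}

\maketitle

\section{Introduction and presentation of the main results}

A pinning model describes a polymer which is rewarded or penalized at each contact with a line carrying random charges. The set of contacts is modeled by a renewal process $\tau=\{0=\tau_0<\tau_1<\dots\}$ of law $\bP$, with
\begin{equation}
K(n):=\bP(\tau_1=n)=\frac{L(n)}{n^{1+\ga}},\qquad n\ge1,
\end{equation}
where $\ga\in(0,1)$ and $L$ is positive and slowly varying. We take $\tau$ recurrent, which only amounts to a shift of the parameter $h$ below \cite[Chapter 1]{Book}. The charges $(\go_n)_{n\ge1}$, of law $\bbP$, are i.i.d.\ and centered with unit variance, and $\gl(\gb):=\log\bbE[e^{\gb\go_1}]$ is finite for every real $\gb$. For $\gb\ge0$ we set
\[
\xi_n:=e^{\gb\go_n-\gl(\gb)},\qquad \eta_n:=\xi_n-1,\qquad \chi=\chi(\gb):=\Var(\xi_1).
\]
The free and constrained partition functions are
\begin{equation}
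Z^f_N(h):=\bE\Big[\prod_{n\in\tau\cap[1,N]}e^h\xi_n\Big],\qquad
Z_N(h):=\bE\Big[\ind_{\{N\in\tau\}}\prod_{n\in\tau\cap[1,N]}e^h\xi_n\Big].
\end{equation}
Both yield the same quenched free energy \cite[Chapter 4]{Book}: almost surely,
\[
\tf^q(\gb,h):=\lim_{N\to\infty}\frac1N\bbE\log Z_N(h)=\lim_{N\to\infty}\frac1N\log Z^f_N(h)\ge0 .
\]
The quenched critical point is $h_c(\gb):=\inf\{h:\tf^q(\gb,h)>0\}$.

We have included $-\gl(\gb)$ in the weights, so that the annealed free energy is $\tf(h):=\tf^q(0,h)$ and \emph{the annealed critical point is $0$}. For $h>0$, $\tf(h)$ solves $\bE[e^{-\tf(h)\tau_1}]=e^{-h}$, and $\tf(h)=h^{1/\ga+o(1)}$ as $h\to0^+$. Jensen's inequality gives $\tf^q(\gb,h)\le\tf(h)$ and $h_c(\gb)\ge0$.

We write $Z_N:=Z_N(0)$ and $W_N:=Z_N^f(0)$. The sequence $(W_N)$ is a positive martingale for $\cF_N:=\gs(\go_1,\dots,\go_N)$, and we call its limit $W_\infty$. Its $\mathbb L^2$ threshold is
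\begin{equation}
\gb_2:=\sup\{\gb\ge0:\chi(\gb)G\le1\},\qquad G:=\sum_{n\ge1}u(n)^2,\qquad u(n):=\bP(n\in\tau),
\end{equation}
with $\gb_2=0$ if $G=\infty$. The sum $G$ is finite for $\ga<1/2$ and infinite for $\ga>1/2$. As $\chi$ is continuous and strictly increasing, $\chi(\gb_2)G=1$ when $0<\gb_2<\infty$.

\medskip

The Harris criterion predicts that for $\ga<1/2$ a small amount of disorder changes neither the critical point nor the critical exponent. This was proved for Gaussian charges by Alexander \cite{Ale} and Toninelli \cite{Ton}. In the same perturbative setting, Giacomin and Toninelli \cite{GT} obtained the sharp relation $\tf^q(\gb,h)\sim\tf(h)$. Lacoin \cite{Lac} showed for general charges that $W_\infty>0$ implies that $h_c(\gb)=0$ and that the exponent is $1/\ga$, and checked that $W_\infty>0$ for $\gb<\gb_2$. Cheliotis and den Hollander \cite{CdH} gave an entropy criterion for $h_c(\gb)>0$, and proved that there is a single threshold in $\gb$, which is at least $\gb_2$. Berger and Lacoin \cite{BL}, completing \cite{DGLT,GLT}, proved that this threshold is zero exactly when $G=\infty$.

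These works do not say whether equality of the critical points forces equality of the exponents, or positivity of $W_\infty$. The natural conjecture for $\ga<1/2$ is that, for every $\gb>0$,
\begin{equation}\label{conj}
h_c(\gb)=0\iff W_\infty>0\iff \tf^q(\gb,h)\sim\tf(h)\ \text{ as }h\to0^+.
\end{equation}
We prove that the second equivalence always holds. The first one holds for all $\gb\neq\gb_2$, and can fail at $\gb_2$. Set
\begin{equation}
p:=\frac1{1-\ga},\qquad \gb_c:=\sup\big\{\gb\ge0:\ \bbE[Z_n^p]\le1\text{ for all }n\ge 1\big\}\in[0,\infty].
\end{equation}

\begin{theorem}\label{main}
For $\ga\in(0,1)$ and $\gb>0$, the following are equivalent:
\begin{itemize}
\item[(i)] $h_c(\gb)=0$;
\item[(ii)] $\bbE[Z_n^p]\le1$ for all $n\ge1$;
\item[(iii)] $\gb\le\gb_c$;
\item[(iv)] $\liminf_{h\to0^+}\tf^q(\gb,h)/\tf(h)>0$.
\end{itemize}
In particular the quenched exponent is $1/\ga$ as soon as the critical points coincide. One always has $\gb_c\ge\gb_2$, with equality if $\ga\ge1/2$. If $\ga=1/2$ and $\gb\le\gb_2$, then $\tf^q(\gb,h)\sim\tf(h)$.
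\end{theorem}

\begin{theorem}\label{sharp}
Let $\ga\in(0,1/2)$ and $\gb>0$.
\begin{itemize}
\item[(a)] If $\gb<\gb_c$, or if $\gb=\gb_c>\gb_2$, then $(W_N)$ is bounded in $\mathbb L^q$ for all $q<p$, $W_\infty>0$ a.s., and
\[
\lim_{h\to0^+}\frac{\tf^q(\gb,h)}{\tf(h)}=1 .
\]
\item[(b)] If $\gb=\gb_c=\gb_2$, then $W_\infty=0$ a.s., and
\[
0<\liminf_{h\to0^+}\frac{\tf^q(\gb,h)}{\tf(h)}\le\limsup_{h\to0^+}\frac{\tf^q(\gb,h)}{\tf(h)}<1 .
\]
\item[(c)] If $\gb>\gb_c$, then $W_\infty=0$ a.s.\ and $h_c(\gb)>0$.
\end{itemize}
\end{theorem}

Both behaviors at $\gb_c$ occur, and the value of $\ga$ does not always decide between them.

\begin{theorem}\label{both}
Let $\ga\in(0,1/2)$.
\begin{itemize}
\item[(a)] If $\ga<2/5$ and $\gb_2<\infty$, then $\gb_c>\gb_2$.
\item[(b)] Given $\Lambda\ge1$ and the law of $\go_1$, there is $\ga_0<1/2$ with the following property. If $\ga\in(\ga_0,1/2)$ and $\Lambda^{-1}\le n^{1-\ga}u(n)\le\Lambda$ for all $n\ge1$, then $\gb_c=\gb_2<\infty$.
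\item[(c)] For every $K$, there is a two-valued law for $\go_1$ such that $\gb_c>\gb_2$.
\end{itemize}
\end{theorem}

\begin{rem}\rm
Take $\bE[z^{\tau_1}]=1-(1-z)^\ga$, so that $u(n)=\Gamma(n+\ga)/(\Gamma(\ga)n!)$. By Gautschi's inequality, the bounds in (b) hold with $\Lambda=7$ for all $\ga\in[1/4,1/2)$. Gauss' summation formula gives $1+G=\Gamma(1-2\ga)/\Gamma(1-\ga)^2$. For Gaussian charges and $\ga$ close enough to $1/2$, the critical temperature is therefore explicit:
\[
\gb_c^2=-\log\Big(1-\frac{\Gamma(1-\ga)^2}{\Gamma(1-2\ga)}\Big),
\]
and the first equivalence in \eqref{conj} fails at $\gb_c$. We have no explicit test for $\gb_c=\gb_2$ when $\ga\in[2/5,1/2)$. We also do not decide whether $W_\infty>0$ when $\ga=1/2$ and $\gb=\gb_2$.
\end{rem}

\begin{rem}\rm
The closest results concern directed polymers. Junk and Lacoin \cite{JL1,JL2} proved that strong and very strong disorder are equivalent above $\gb_2$; see \cite{JL3} for the near-critical behavior. Our Propositions \ref{detect} and \ref{mart} follow their plan. The exponent $p$ plays the role of their $1+2/d$, and it also appears for pinning with heavy-tailed charges \cite{LS}. In \cite{JL2} the behavior at $\gb_c$ when $\gb_c=\gb_2>0$ is left open, and $\gb_c>\gb_2$ is expected away from marginal cases. Theorem \ref{both}(b) shows that the pinning analogue of this expectation is false. The value $2/5$ in Theorem \ref{both}(a) is the one found by Alexander and Berger \cite{AB} for the pinning of a renewal on an independent copy of itself, a model linked to ours by size-biasing as in \cite{Bir}.
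\end{rem}

The proofs are organized around the partition function with a uniform starting point. For a finite set $\gs=\{s_0<\dots<s_k\}$, let $K(\gs):=\prod_{i=1}^kK(s_i-s_{i-1})$ and $\xi^\gs:=\prod_{s\in\gs}\xi_s$. With $\bK(n):=\bP(\tau_1>n)$, we define for nonempty $\gs\subset\{1,\dots,N\}$
\begin{equation}
\nu_N(\gs):=\frac1NK(\gs)\bK(N-\max\gs).
\end{equation}
This is the law of the trace on $[1,N]$ of a renewal started from a uniform point of $\{1,\dots,N\}$. We set
\begin{equation}
V_N:=\sum_\gs\nu_N(\gs)\xi^\gs,\qquad d_N:=\bbE|V_N-1| .
\end{equation}
We first gather some elementary facts.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] For $r\ge1$, $\bbE[Z_n^r]$ and $\bbE[W_n^r]$ are continuous and nondecreasing in $\gb$.
\item[(b)] If $r>0$ and $\sup_n\bbE[Z_n^r]<\infty$, then $\bbE[Z_n^r]\le1$ for all $n$. For $r=2$ this happens if and only if $\gb\le\gb_2$. If $\gb<\gb_2$, then $(W_n)$ is bounded in $\mathbb L^2$.
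\item[(c)] If $0<\gb\le\gb_2$, then $\Var V_N$ is bounded. It tends to $0$ if moreover $\ga=1/2$.
\item[(d)] $\bbP(W_\infty>0)\in\{0,1\}$, and if $W_\infty>0$ a.s.\ then $d_N\to0$.
\end{itemize}
\end{lemma}

The first proposition shows that $V_N$ governs the free energy.

\begin{proposition}\label{free}
\begin{itemize}
\item[(a)] If $\sup_N\Var V_N<\infty$, then $\liminf_{h\to0^+}\tf^q(\gb,h)/\tf(h)>0$.
\item[(b)] If $d_N\to0$, then $\tf^q(\gb,h)\sim\tf(h)$ as $h\to0^+$.
\item[(c)] There is $c>0$ such that $\tf^q(\gb,h)\le(1-c\,d_{\lfloor1/\tf(h)\rfloor}^2)\tf(h)$ for small $h>0$.
\item[(d)] If $V_N\to0$ in probability, then $h_c(\gb)>0$.
\end{itemize}
\end{proposition}

The next three deal in turn with $\gb>\gb_c$, with $\gb_2<\gb\le\gb_c$ and with $\gb=\gb_2$.

\begin{proposition}\label{detect}
If $\bbE[Z_n^p]>1$ for some $n$, then $V_N\to0$ in probability.
\end{proposition}

\begin{proposition}\label{mart}
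Let $\ga<1/2$ and $\gb>\gb_2$. If $\bbE[Z_n^p]\le1$ for all $n$, then there is $C$ such that $\bbP(\sup_nW_n>t)\le Ct^{-p}$ for all $t>1$.
\end{proposition}

\begin{proposition}\label{open}
Let $\ga<1/2$ and $\gb_2<\infty$. If $\liminf_Nd_N=0$ at $\gb=\gb_2$, then $\gb_c>\gb_2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
If $\gb_2>0$ then $p\le2$, so $\gb_c\ge\gb_2$ by Lemma \ref{basic}(b). If $\ga\ge1/2$ then $p\ge2$, and the same lemma gives $\gb_c\le\gb_2$.

Lemma \ref{basic}(a) gives (ii)$\Leftrightarrow$(iii), and (iv)$\Rightarrow$(i) is clear. Propositions \ref{detect} and \ref{free}(d) give (i)$\Rightarrow$(ii). Assume now (iii). If $\gb\le\gb_2$, then (iv) and the claim for $\ga=1/2$ follow from Lemma \ref{basic}(c) and Proposition \ref{free}(a),(b). If $\gb_2<\gb\le\gb_c$, then $\ga<1/2$, and $(W_n)$ is uniformly integrable by Proposition \ref{mart}. Lemma \ref{basic}(d) and Proposition \ref{free}(b) then give (iv).
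\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
In case (a), either $\gb<\gb_2$, or $\gb\le\gb'$ for some finite $\gb'\in(\gb_2,\gb_c]$. By Lemma \ref{basic}(a),(b) and Proposition \ref{mart}, $(W_n)$ is bounded in $\mathbb L^q$ for $q<p$. Hence $W_\infty>0$, $d_N\to0$, and Proposition \ref{free}(b) applies.

In case (b), $\liminf d_N>0$ by Proposition \ref{open}. We conclude with Lemma \ref{basic}(d), Proposition \ref{free}(c) and Theorem \ref{main}. In case (c), $V_N\to0$ in probability by Proposition \ref{detect}, and we use Lemma \ref{basic}(d) and Proposition \ref{free}(d).
\end{proof}

\section{Proofs}

Unless otherwise stated, $c$ and $C$ are positive constants that depend only on $K$. We write $\theta$ for the shift of the environment, $U(n):=\sum_{i=0}^nu(i)$, and, when a scale $N$ is fixed, $B_k:=\{(k-1)N+1,\dots,kN\}$. By Karamata's theorem \cite{BGT} and Doney's local renewal theorem \cite{Don},
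\begin{equation}\label{rv}
\bK(n)\sim\frac{nK(n)}\ga,\qquad u(n)\sim\frac{\sin(\pi\ga)}{\pi n\bK(n)},\qquad U(n)\sim\frac{nu(n)}\ga .
\end{equation}
We use \eqref{rv} and Potter's bounds \cite[Theorem 1.5.6]{BGT} freely. We also need the von Bahr--Esseen inequality \cite{vBE}: for martingale differences $(D_k)$ and $q\in[1,2]$,
\begin{equation}\label{vbe}
\bbE\Big|\sum_kD_k\Big|^q\le2\sum_k\bbE|D_k|^q .
\end{equation}

\subsection{Preliminaries and proof of Lemma \ref{basic}}

The next observation transfers concentration from $V_N$ to any restricted partition function.

\begin{lemma}\label{harris}
Let $X=\sum_\gs w(\gs)\xi^\gs$ and $X'=\sum_\gs w'(\gs)\xi^\gs$ be finite sums with deterministic weights $0\le w\le w'$. Then $\bbE|X-\bbE X|\le\bbE|X'-\bbE X'|$ and $\Var X\le\Var X'$.
\end{lemma}

\begin{proof}
The event $D=\{X>\bbE X\}$ and the variable $X'-X$ are increasing in $\xi$. By the Harris--FKG inequality,
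\[
\bbE|X-\bbE X|=2\Cov(X,\ind_D)\le2\Cov(X',\ind_D)\le\bbE|X'-\bbE X'| .
\]
The second claim holds because $\Cov(\xi^\gs,\xi^{\gs'})\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{basic}]
(a) Continuity follows from dominated convergence. Let $\gb<\gb'$, with corresponding weights $\xi,\xi'$ at a given site. As a function of the charge, $\xi'-\xi$ changes sign once, from negative to positive, at a point $w_0$. For $\varphi$ convex and differentiable, this gives
\[
\varphi(\xi')-\varphi(\xi)\ge\varphi'(\xi)(\xi'-\xi)\ge\varphi'(\xi(w_0))(\xi'-\xi),
\]
so $\bbE\varphi(\xi')\ge\bbE\varphi(\xi)$. Since $Z_n$ and $W_n$ are affine in each weight, we can replace the weights one at a time.

(b) The first claim follows from $Z_{n+m}\ge Z_n\cdot Z_m\circ\theta^n$, in which the two factors are independent. The intersection of two independent copies of $\tau$ is a renewal whose inter-arrival law $K'$ has mass $G/(1+G)$, read as $1$ if $G=\infty$. We have $\bbE[Z_n^2]=\sum_k(1+\chi)^kK'^{*k}(n)$. This is a renewal probability if $\gb\le\gb_2$, and is unbounded otherwise. Finally $\bbE[W_n^2]\le\sum_{k\ge0}(\chi G)^k$.

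(c) Expanding $\xi^\gs=\prod_{s\in\gs}(1+\eta_s)$, we get
\begin{equation}\label{chaos}
V_N=1+\sum_{k\ge1}\ \sum_{1\le n_1<\dots<n_k\le N}\frac{U(n_1-1)}N\prod_{i=2}^ku(n_i-n_{i-1})\prod_{i=1}^k\eta_{n_i}.
\end{equation}
Let $v$ be the sum over $k\ge0$ of the $k$-th convolution powers of $g\mapsto\chi u(g)^2\ind_{\{g\ge1\}}$, and let $\Phi(T):=\chi\sum_{t=0}^Tv(t)$. Then
\begin{equation}\label{var}
\Var V_N=\sum_{n=1}^N\frac{U(n-1)^2}{N^2}\,\Phi(N-n).
\end{equation}
When $\chi G\le1$,
\begin{equation}\label{Phi}
\Phi(T)\le\frac{\chi}{1-\chi\sum_{g=1}^Tu(g)^2}\le\frac1{\sum_{g>T}u(g)^2}.
\end{equation}
Hence $\Var V_N\le U(N)^2/(N\sum_{g>N}u(g)^2)$, which tends to $(1-2\ga)/\ga^2$ by Karamata's theorem.

(d) Let $\mu_n(x):=\sum_{y=0}^nZ_yK(x-y)$ for $x>n$, so that $\sum_{x>n}\mu_n(x)=W_n$. We decompose $W_N$ according to the first contact $x$ after $n$. Given $\cF_n$, the terms $x>R$ have total mean $\sum_{x>R}\mu_n(x)$, whatever $N\ge n$ is. We can thus let $N\to\infty$ and obtain
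\[
W_\infty=\sum_{x>n}\mu_n(x)\,\xi_x\,W_\infty\circ\theta^x .
\]
So $\{W_\infty>0\}$ is a tail event, and $\bbE[W_\infty|\cF_n]=W_n\bbE W_\infty$. If $W_\infty>0$, letting $n\to\infty$ gives $\bbE W_\infty=1$, and therefore $W_n\to W_\infty$ in $\mathbb L^1$. Since $V_N=\frac1N\sum_{x=1}^N\xi_xW_{N-x}\circ\theta^x$, the ergodic theorem yields $V_N\to1$ in $\mathbb L^1$.
\end{proof}

\subsection{Proof of Proposition \ref{free}(a) and (b)}

Given $N,j\ge1$, let
\[
X:=\frac{\bK(N)}N\sum_{\gs\subset B_1,\ |\gs|\ge j}K(\gs)\xi^\gs .
\]
Its weights are at most $\nu_N$, so $\bbE|X-\bbE X|\le d_N$ and $\bbE[X^2]\le\bbE[V_N^2]$. We claim that if $x>0$ and $\gd:=\bbP(X\ge x)>0$, then for $h\ge0$
\begin{equation}\label{block}
\tf^q(\gb,h)\ge\frac\gd N\big(hj+\log x+3\log\gd-C\big).
\end{equation}
Let $k_1<k_2<\dots$ be the indices $k\ge1$ such that $X\circ\theta^{(k-1)N}\ge x$, and let $k_0=0$. In $Z^f_{k_mN}(h)$, keep the trajectories that visit each of $B_{k_1},\dots,B_{k_m}$ at least $j$ times and visit no other block. The jump into $B_{k_i}$ has length at most $2(k_i-k_{i-1})N$, so its probability is at least $c(k_i-k_{i-1})^{-3}\bK(N)/N$. Therefore
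\[
Z^f_{k_mN}(h)\ge\bK(N)\prod_{i=1}^m\big(c\,(k_i-k_{i-1})^{-3}e^{hj}x\big).
\]
The gaps $k_i-k_{i-1}$ are i.i.d.\ with mean $1/\gd$, so \eqref{block} follows from the law of large numbers and Jensen's inequality.

Write $\tf=\tf(h)$. By Karamata's Tauberian theorem, as $h\to0^+$ we have $h\sim\Gamma(1-\ga)\bK(1/\tf)$ and $1-\bE[e^{-z\tf\tau_1}]\sim z^\ga h$ for $z>0$. Thus $\tf\,\tau_{\lfloor t/h\rfloor}$ converges in law to $S_t$, where $S$ is the stable subordinator whose Laplace transform at time $t$ is $e^{-tz^\ga}$.

Fix $0<r<s$ and $0<t<t'$, and choose $N=\lceil s/\tf\rceil$ and $j=\lceil t/h\rceil$. In
\[
\bbE X=\frac{\bK(N)}N\sum_{y=1}^N\sum_{i\ge j-1}\bP(y+\tau_i\le N),
\]
keep the terms with $y\le r/\tf$ and $i\le t'/h$. This gives
\begin{equation}\label{mean}
\liminf_{h\to0^+}\bbE X\ge\frac{(t'-t)\,r}{\Gamma(1-\ga)s^{1+\ga}}\,\bP(S_{t'}\le s-r)=:4x .
\end{equation}

For (a), take $t'=2t$, $s=t^{1/\ga}$ and $r=s/2$. By scaling, $x>0$ does not depend on $t$. By the Paley--Zygmund inequality, $\gd\ge x^2/\sup_N\bbE[V_N^2]$ for small $h$. As $hj\ge t$, we can fix $t$ so large that the bracket in \eqref{block} is at least $1$. Since $1/N\sim\tf/s$, this proves (a).

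For (b), take $t$ an integer, $t'=t+1$, $r=1$ and $s=\ga t'+1$. Since $d_N\to0$, we have $\gd\to1$, and \eqref{block} gives
\[
\liminf_{h\to0^+}\frac{\tf^q(\gb,h)}{\tf(h)}\ge\frac{t+\log x-C}{\ga(t+1)+1}.
\]
We have $\sup_{z>0}(z^\ga-\ga z)=1-\ga$, so Cram\'er's theorem gives $\log x=-(1-\ga)t+o(t)$. The right-hand side thus tends to $1$ as $t\to\infty$. \qed

\subsection{Proof of Proposition \ref{free}(c)}

Let $\tf=\tf(h)$ and $N=\lfloor1/\tf\rfloor$. Let $\bP_h$ be the law of the recurrent renewal with inter-arrival distribution $K_h(n):=e^{h-\tf n}K(n)$. Define $M_0:=1$ and
\[
M_k:=\bE_h\Big[\prod_{i\in\tau\cap(B_2\cup B_4\cup\dots\cup B_{2k})}\xi_i\Big].
\]
We have $Z_n(h)\le e^{\tf n}\bE_h[\prod_{i\in\tau\cap[1,n]}\xi_i]$. Applying Jensen's inequality to the charges in the odd blocks, we get
\begin{equation}\label{odd}
\bbE\log Z_{2kN}(h)\le2kN\tf+\bbE\log M_k .
\end{equation}
Now $R_k:=M_k/M_{k-1}=\sum_{\gs\subset B_{2k}}\mu(\gs)\xi^\gs$, where $\mu$ is an $\cF_{(2k-2)N}$-measurable probability. It is a mixture over $y$ of the laws of $\tau\cap B_{2k}$ under $\bP_h$, given that $y$ is the last contact in $[0,(2k-2)N]$. We claim that each of these laws is at least $c$ times the translate of $\nu_N$ to $B_{2k}$.

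To see this, move $(2k-2)N$ to the origin, so that $y\le0$, and let $z$ be the first contact after $0$. Fix $x\in(N,2N]$. Given a value $z\le N/2$, the probability that $x$ is the first contact after $N$ is at least
\[
\sum_{0\le i\le N/2}\bP_h(i\in\tau)K_h(x-z-i)\ge c\,U(\lfloor N/2\rfloor)K(N)\ge c/N .
\]
Given $\{z>N/2\}$, it is at least $K_h(x-y)/\sum_{r>N/2-y}K_h(r)$. In this sum $r\ge(x-y)/4$ and $r-(x-y)>-3N/2$. Hence $K(r)\le CK(x-y)$, and the sum is at most $CK_h(x-y)\sum_{m>-3N/2}e^{-\tf m}\le CNK_h(x-y)$. In both cases the probability is at least $c/N$.

Moreover $K_h(\gs)\ge e^{-1}K(\gs)$ for $\gs$ contained in one block, and for $0\le r<N$,
\[
\bP_h(\tau_1>r)\ge e^{-2}\big(\bK(r)-\bK(2N)\big)\ge c\bK(r).
\]
The claim follows.

Write $\bbE'$ for the expectation given $\cF_{(2k-2)N}$. Lemma \ref{harris} yields $\bbE'|R_k-1|\ge c\,d_N$. Using $\bbE'R_k=1$ and the Cauchy--Schwarz inequality,
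\[
\bbE'\log R_k\le2\bbE'[\sqrt{R_k}-1]=-\bbE'[(\sqrt{R_k}-1)^2]\le-\tfrac14(\bbE'|R_k-1|)^2\le-c\,d_N^2 .
\]
With \eqref{odd}, this gives $\tf^q(\gb,h)\le\tf-c\,d_N^2/(2N)$, and $1/N\ge\tf$. \qed

\subsection{Long jumps and proof of Proposition \ref{free}(d)}\label{long}

The following decomposition is a variant of the coarse graining used with fractional moments in \cite{DGLT,GLT}. It will serve again for Proposition \ref{open}.

Fix $N$ and $h\ge0$. Call a jump \emph{long} if it exceeds $N$, and set $K_>(g):=K(g)\ind_{\{g>N\}}$. Let $\Sigma(x,y)$ be the collection of sets $\gs$ with minimum $x$, maximum $y$ and no long jump. Put
\[
Z^{\le}(x,y):=\sum_{\gs\in\Sigma(x,y)}K(\gs)e^{h|\gs|}\xi^\gs .
\]
Let $a(x)$ be the total weight of the trajectories from $0$ to $x$ whose first and last jumps are long, the factor $e^h\xi_x$ being omitted. Then
\begin{equation}\label{rec}
a(x)=K_>(x)+\sum_{1\le x'\le y<x}a(x')Z^\le(x',y)K_>(x-y).
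\end{equation}
Set $A_k:=a(kN)$. Since $K_>$ vanishes on $[0,N]$, and $K_>(g)\le CK_>(g+i)$ for $0\le i<N$,
\begin{equation}\label{env}
\text{for }x\in B_k,\qquad a(x)\text{ is }\cF_{(k-1)N}\text{-measurable and }\ a(x)\le CA_k .
\end{equation}
Given $n$, choose $k$ such that $kN-(N+1+n)\in(N,2N]$. Then
\[
A_k\ge K(N+1)\,\xi_{N+1}\,\big(Z_n(h)\circ\theta^{N+1}\big)\min_{g\le2N}K(g).
\]
Consequently, for any $r>0$,
\begin{equation}\label{AZ}
\sup_k\bbE[A_k^r]<\infty\quad\Longrightarrow\quad\sup_n\bbE[Z_n(h)^r]<\infty .
\end{equation}

For $j\ge0$, define
\[
X_j:=\frac{\bK(N)}N\sum_{x\in B_1,\ y\in B_{j+1}}\ \sum_{\gs\in\Sigma(x,y)}K(\gs)\xi^\gs .
\]
The weights of $X_j$ are at most $(j+1)\nu_{(j+1)N}$. Let $u_\le$ be the renewal function of the defective law $K-K_>$. Since $\sum_{g\le N}gK(g)\le CN\bK(N)$, there is $c_0>0$ such that $\sum_{g\le N}K(g)e^{c_0g/N}\le1-\bK(N)/2$ for all $N$. Hence $\sum_gu_\le(g)e^{c_0g/N}\le2/\bK(N)$, and
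\begin{equation}\label{EX}
\bbE X_j\le\bK(N)\sum_{g\ge(j-1)N}u_\le(g)\le2e^{-c_0(j-1)} .
\end{equation}

We now prove (d). Take $h=c_0/(2N)$. If $y\in B_{k+j}$, then $K_>(iN-y)$ vanishes unless $k+j<i$, in which case it is at most $C(i-k-j)^{-1-\ga/2}\bK(N)/N$. By \eqref{rec} and \eqref{env},
\[
A_i\le1+C\sum_{\substack{k\ge1,\ j\ge0\\k+j<i}}(i-k-j)^{-1-\ga/2}e^{c_0(j+1)/2}A_k\cdot X_j\circ\theta^{(k-1)N},
\]
and the last two factors are independent. Fix $s\in(\frac1{1+\ga/2},1)$. By subadditivity of $x\mapsto x^s$,
\[
\bbE[A_i^s]\le1+C\Big(\sum_{j\ge0}e^{sc_0(j+1)/2}\,\bbE[X_j^s]\Big)\max_{k<i}\bbE[A_k^s].
\]
For each $j$ we have $\bbE[X_j^s]\le(j+1)^s\bbE[V_{(j+1)N}^s]$, which tends to $0$ as $N\to\infty$ because $V_N\to0$ in probability and $\bbE V_N=1$. By \eqref{EX} and dominated convergence, the coefficient of the maximum is at most $1/2$ for large $N$. Then $\bbE[A_i^s]\le2$ for all $i$ by induction. By \eqref{AZ} and Jensen's inequality, $\tf^q(\gb,h)=0$. \qed

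\subsection{Proof of Proposition \ref{detect}}

As in \cite{JL1}, we look for stretches of logarithmic length with a very large partition function. They are absent under $\bbP$ and present under the size-biased law.

Fix $n$ with $\bbE[Z_n^p]>1$, and let $\psi(r):=\log\bbE[Z_n^r]$. This function is convex, and $\psi(1)\le0<\psi(p)$. Set
\[
b:=\psi'(p)>0,\qquad I:=pb-\psi(p),\qquad J:=I-b .
\]
Convexity gives $J\ge-\psi(1)\ge0$, so $I>0$. Since $I<pb$, we have $J<(1-1/p)I=\ga I$. We can thus choose $\gamma$ and $\ga'$ with $\gamma I>1$ and $\gamma J<\ga'<\ga$. Let $k:=\lceil\gamma\log N\rceil$ and
\[
\Pi_x:=\prod_{i=0}^{k-1}Z_n\circ\theta^{x+in},\qquad D_x:=\{\Pi_x\ge e^{kb}\},\qquad D:=\bigcup_{x=1}^{N-kn}D_x .
\]
Markov's inequality gives $\bbP(D)\le Ne^{-kI}\to0$. Under the law with density $\Pi_0^pe^{-k\psi(p)}$, the variable $\log\Pi_0$ is a sum of $k$ i.i.d.\ terms with mean $b$ and finite variance. By the central limit theorem and the inequality $W_{kn}\ge\Pi_0$,
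\begin{equation}\label{success}
\bbE[W_{kn}\ind_{D_0}]\ge\bbE[\Pi_0\ind_{D_0}]\ge e^{k\psi(p)-(p-1)kb-O(\sqrt k)}=N^{-\gamma J+o(1)} .
\end{equation}

Now sample $x_0$ uniformly in $\{1,\dots,N\}$, and $\tau$ independently. Given these, sample independent charges, with the law tilted by $\xi_i$ at the sites $i\in x_0+\tau$ and with the original law elsewhere. The resulting law of $(\go_1,\dots,\go_N)$ has density $V_N$ with respect to $\bbP$.

Let $T_0:=x_0$, and let $T_{i+1}$ be the first point of $x_0+\tau$ in $[T_i+kn,\infty)$. Given the contacts and the charges up to $T_i$, the next $kn$ charges have density $W_{kn}$. The event $D_{T_i}$ depends only on charges in $(T_i,T_{i+1}]$. Hence the events $D_{T_i}$ are independent, and their probability is the left-hand side of \eqref{success}.

With $m:=\lfloor N^{\ga'}\rfloor$, one of $D_{T_0},\dots,D_{T_{m-1}}$ therefore occurs with probability tending to $1$. Also $T_m\le x_0+\tau_{mkn}$, and $\tau_{mkn}/N\to0$ in probability since $\ga'<\ga$. So $T_m\le N$ with probability tending to $1$. We conclude that $\bbE[V_N\ind_{D^c}]\to0$, and
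\[
\bbE[V_N\wedge1]\le\bbP(D)+\bbE[V_N\ind_{D^c}]\to0 . \qed
\]

\subsection{Proof of Proposition \ref{mart}}

In this subsection constants may depend on $\gb$ and on the law of $\go_1$. Let $Y_n:=Z_n/\xi_n=\sum_{y=0}^{n-1}Z_yK(n-y)$. This variable is $\cF_{n-1}$-measurable, and $W_n-W_{n-1}=\eta_nY_n$.

For $t>1$, let $\pi_m:=\bbP(\max_{n\le m}Z_n\ge t)$. Restarting the system each time the level $t$ is reached, and using $Z_{n+n'}\ge Z_n\cdot Z_{n'}\circ\theta^n$, we get
\[
\pi_m^k\le\bbP\Big(\max_{n\le km}Z_n\ge t^k\Big)\le km\,t^{-kp}.
\]
Letting $k\to\infty$ gives $\pi_m\le t^{-p}$. Since $Y^*:=\sup_nY_n\le\sup_{n\ge0}Z_n$ and $p<2$, we obtain
\begin{equation}\label{tailY}
\bbP(Y^*>t)\le t^{-p},\qquad \bbE[(Y^*\wedge t)^2]\le Ct^{2-p}.
\end{equation}

We must pass from $Y^*$ to $\sum_nY_n^2$. For this we use a quadratic functional whose drift is positive because $\gb>\gb_2$. The idea goes back to Carmona and Hu \cite{CH}; see also \cite{JL1} and \cite[Appendix A]{Over}. For $j>n$, let $m_n(j):=\bbE[Y_j|\cF_n]$. Then $m_{n-1}(n)=Y_n$, and
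\begin{equation}\label{incr}
m_n(j)=m_{n-1}(j)+\eta_nY_nu(j-n).
\end{equation}
Choose $\ell$ such that $\chi\sum_{i=1}^\ell u(i)^2>1$. For $1\le i\le\ell$,
\[
m_{n-1}(n+i)=\sum_{y=0}^{n-1}Z_y\sum_{i'=0}^iK(n+i'-y)u(i-i').
\]
The ratio $K(g+i')/K(g)$ is bounded for $g\ge1$ and $i'\le\ell$. Hence
\begin{equation}\label{comp}
u(i)Y_n\le m_{n-1}(n+i)\le CY_n .
\end{equation}
For a constant $M>0$, let $\eta'_n:=\eta_n\wedge M$ and
\[
Q_n:=\sum_{i=1}^\ell m_n(n+i)^2,\qquad Q'_n:=\sum_{i=1}^\ell\big(m_{n-1}(n+i)+\eta'_nY_nu(i)\big)^2 .
\]
As $-1\le\eta'_n\le\eta_n$, \eqref{incr} and \eqref{comp} give $Q_n'\le Q_n$. Since $Q_{n-1}\le Y_n^2+\sum_{i=1}^\ell m_{n-1}(n+i)^2$, we also have
\[
\bbE[Q_n'|\cF_{n-1}]-Q_{n-1}\ge Y_n^2\Big(\bbE[(\eta_1')^2]\sum_{i=1}^\ell u(i)^2-1-C|\bbE\eta_1'|\Big),
\]
with $C$ independent of $M$. We fix $M$ so large that the bracket is positive. Then $Q_n'\le CY_n^2$ by \eqref{comp}.

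Let $T:=\max\{n\le N:Y_1,\dots,Y_n\le t\}$. We have $T\ge1$ and $\{T\ge n\}\in\cF_{n-1}$. Therefore
\[
c\,\bbE\sum_{n=1}^TY_n^2\le\bbE\sum_{n=1}^T(Q_n'-Q_{n-1})\le\bbE Q'_T\le C\,\bbE[(Y^*\wedge t)^2].
\]
By \eqref{tailY}, $\bbE[W_T^2]=1+\chi\bbE\sum_{n\le T}Y_n^2\le Ct^{2-p}$. Doob's inequality gives, uniformly in $N$,
\[
\bbP\Big(\max_{n\le N}W_n>t\Big)\le\bbP(Y^*>t)+t^{-2}\bbE[W_T^2]\le Ct^{-p}. \qed
\]

\subsection{Proof of Proposition \ref{open}}

We use the notation of Section \ref{long} with $h=0$. Fix $q\in(p,2)$, and $\zeta\in(1/q,1-\ga)$. Let $\Delta(x,y):=Z^\le(x,y)-u_\le(y-x)$ be the centered version of $Z^\le$. In \eqref{rec}, write $Z^\le=u_\le+\Delta$ and iterate the part containing $u_\le$. This gives
\begin{equation}\label{duh}
a(x)=\rho(x)+\sum_{1\le x'\le y<x}a(x')\Delta(x',y)\rho(x-y),
\end{equation}
where
\[
\rho:=K_>*\sum_{m\ge0}(u_\le*K_>)^{*m}=K_>+K_>*u*K_> .
\]
Here $\rho(g)\le u(g)\le1$, and $\rho(g)=0$ for $g\le N$. In the triple convolution, one of the three arguments is at least $g/3$. Thus, for $g>N$,
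\[
\rho(g)\le K(g)+C\bK(N)^2u(g)+C\bK(N)K(g)U(g)\le C\bK(N)^2u(g),
\]
where we used \eqref{rv} and $\bK(g)\le\bK(N)$. For $y\in B_{k+j}$, it follows that $\rho(iN-y)$ vanishes unless $k+j<i$, and that in this case
\begin{equation}\label{rho}
\rho(iN-y)\le C(i-k-j)^{-\zeta}\,\bK(N)/N .
\end{equation}

Fix $i$. By \eqref{duh}, $A_i=\rho(iN)+\sum_{k+j<i}D_{k,j}$, where
\[
D_{k,j}:=\sum_{x\in B_k,\ y\in B_{k+j},\ x\le y}a(x)\Delta(x,y)\rho(iN-y).
\]
Given $\cF_{(k-1)N}$, the variable $D_{k,j}$ has the form $X-\bbE X$, with $X$ as in Lemma \ref{harris}. By \eqref{env} and \eqref{rho}, the weights of $X$ are at most $CA_k(i-k-j)^{-\zeta}$ times those of $X_j\circ\theta^{(k-1)N}$. Applying that lemma and interpolating between $\mathbb L^1$ and $\mathbb L^2$, we get
\[
\|D_{k,j}\|_q\le C(i-k-j)^{-\zeta}\gd_j\|A_k\|_q,\qquad
\gd_j^q:=\big(\bbE|X_j-\bbE X_j|\big)^{2-q}(\Var X_j)^{q-1}.
\]
For fixed $j$, and $k$ running through a residue class modulo $j+1$, the $D_{k,j}$ are martingale differences. Since $\zeta q>1$, \eqref{vbe} yields
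\begin{equation}\label{contr}
\|A_i\|_q\le1+C_*\Big(\sum_{j\ge0}(j+1)\gd_j\Big)\max_{k<i}\|A_k\|_q,
\end{equation}
where $C_*$ depends neither on $N$ nor on $\gb$.

It remains to find $N$ and $\gb>\gb_2$ for which $C_*\sum_j(j+1)\gd_j\le1/2$. By \eqref{chaos}, $\Var V_n$ is a polynomial in $\chi$ of degree at most $n$ with nonnegative coefficients. By Lemmas \ref{harris} and \ref{basic}(c), for $\gb\ge\gb_2$,
\begin{equation}\label{varX}
\Var X_j\le C(j+1)^2\big(\chi(\gb)/\chi(\gb_2)\big)^{(j+1)N}.
\end{equation}
Combining this with \eqref{EX}, we find $c_1>0$ such that $\gd_j\le Ce^{-cj}$ whenever $1\le(\chi(\gb)/\chi(\gb_2))^N\le e^{c_1}$, with constants independent of $N$. We can thus fix $J$ such that $C_*\sum_{j>J}(j+1)\gd_j\le1/4$ under this condition.

Given a large integer $M$, let $N:=\lfloor M/(J+1)\rfloor$. For $j\le J$ the weights of $X_j$ are at most $C_J\nu_M$, where $C_J$ does not depend on $M$. So $\bbE|X_j-\bbE X_j|\le C_Jd_M$. By our assumption and \eqref{varX}, we can choose $M$ such that $C_*\sum_{j\le J}(j+1)\gd_j<1/4$ at $\gb=\gb_2$.

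Now that $N$ is fixed, this inequality and the condition on $\chi(\gb)$ both hold for some $\gb>\gb_2$, by continuity. For this $\gb$, \eqref{contr} gives $\sup_i\|A_i\|_q\le2$. By \eqref{AZ} and Lemma \ref{basic}(b), $\|Z_n\|_p\le\|Z_n\|_q\le1$ for all $n$. Hence $\gb_c\ge\gb>\gb_2$. \qed

\subsection{Proof of Theorem \ref{both}}

We work at $\gb=\gb_2$, where $\chi G=1$. Constants may now depend on the law of $\go_1$.

\medskip

\emph{Part (a).} For $r\in(0,1)$, let $V_N^{(r)}$ be obtained from $V_N$ by replacing each $\xi_n$ by $1+r\eta_n$. Formula \eqref{var}, with $r^2\chi$ in place of $\chi$, gives $\Var V_N^{(r)}\le\chi U(N)^2/(N(1-r))$. Both $\xi_1$ and $1+r\eta_1$ are probability densities with respect to $\bbP$, and
\[
\bbE\big[(\sqrt{\xi_1}-\sqrt{1+r\eta_1})^2\big]\le(1-r)^2\bbE[\eta_1^2/\xi_1]\le C(1-r)^2 .
\]
The squared Hellinger distance is subadditive over products, so
\[
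\bbE\Big|\xi^\gs-\prod_{s\in\gs}(1+r\eta_s)\Big|\le C(1-r)\sqrt{|\gs|}.
\]
Since $\sum_\gs\nu_N(\gs)|\gs|\le U(N)$, we obtain
\[
d_N\le C(1-r)\sqrt{U(N)}+\frac{C\,U(N)}{\sqrt{N(1-r)}}.
\]
With $1-r=N^{-1/5}$, this tends to $0$ if $\ga<2/5$. We conclude by Proposition \ref{open}.

\medskip

\emph{Part (b).} We show that $\liminf_N\Var V_N>0$ and $\sup_N\bbE[V_N^3]<\infty$. As $(\Var V_N)^2\le d_N\,\bbE|V_N-1|^3$, this implies $\liminf d_N>0$. Then $W_\infty=0$ at $\gb_2$ by Lemma \ref{basic}(d), and Theorem \ref{sharp}(a) forces $\gb_c=\gb_2$.

For the variance, note that $\Phi(T)/\chi$ is the mean number of points in $[0,T]$ of a renewal with inter-arrival law $\chi u(\cdot)^2$. By Wald's identity,
\[
\Phi(T)\ge\frac T{\sum_{g\ge1}(g\wedge T)u(g)^2}\ge\frac c{Tu(T)^2}.
\]
The terms $N/3\le n\le2N/3$ in \eqref{var} then give $\liminf\Var V_N>0$.

For the third moment we group the collisions of three replicas into stretches, as is done in \cite{CSZ} for the two-dimensional polymer. The estimate is guided by the absence of the Efimov effect for three particles near dimension two \cite{NFJG}. Let $\gep:=1-2\ga$, and assume $\gep\le1/10$. From here on, constants depend only on $\Lambda$ and on the law of $\go_1$. By \eqref{Phi},
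\begin{equation}\label{Phieps}
\chi=\Phi(0)\le\Lambda^2\gep,\qquad \Phi(T)\le\Lambda^2\gep\,(T+1)^\gep .
\end{equation}
So for small $\gep$ we have $\gb_2\le1$, and $\kappa:=\bbE|\eta_1|^3\le C\chi$. Let $\bar u(m):=C_1m^{\ga-1}$, with $C_1$ so large that $u(m)\le\bar u(m)$ and $U(m)/m\le\bar u(2m)$ for all $m\ge1$.

Expand $\bbE[V_N^3]$ using \eqref{chaos}. The terms that survive are indexed by sites $n_1<\dots<n_k$ in $[1,N]$. Each site is used either by two of the three replicas, with weight $\chi$, or by all three, with weight at most $\kappa$ in absolute value. We attach to $n_i$ a state $s\in[0,2N]$ as follows.
\begin{itemize}
\item If all three replicas use $n_i$, then $s=0$, and we declare the third replica to be idle.
\item Otherwise, $s$ is the distance from $n_i$ to the last site used by the idle replica.
\item If the idle replica has not used any site yet, then $s=N+n_i-n_1$.
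\end{itemize}
If the idle replica uses the next site $n_i+g$, it contributes a factor at most $\bar u(g+s)$ in all three cases. The next site is used by the same pair, by one of the two other pairs, or by all three replicas, and the new state is respectively $s+g$, $g$ or $0$. The weight of one step is thus bounded by the kernel $\cT_0+\cT_1$, where
\begin{align*}
\cT_0\varphi(s)&:=\sum_{g\ge1}\chi u(g)^2\varphi(s+g),\\
\cT_1\varphi(s)&:=\sum_{g\ge1}\big[2\chi u(g)\varphi(g)+\kappa u(g)^2\varphi(0)\big]\bar u(g+s).
\end{align*}
Let $H:=\sum_{m\ge0}(\cT_0+\cT_1)^m\ind_{[0,2N]}$. Summing over $n_1$ and over the replicas that use it, we get
\begin{equation}\label{third}
\bbE[V_N^3]\le1+N\Big[3\chi\frac{U(N)^2}{N^2}H(N)+\kappa\frac{U(N)^3}{N^3}H(0)\Big].
\end{equation}

Let $f(s):=(1+s)^{-1/4}$ and $\mathcal R:=\sum_{m\ge0}\cT_0^m$, so that $\mathcal Rf(s)=\sum_{t\ge0}v(t)f(s+t)$. Summation by parts and \eqref{Phieps} give
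\begin{equation}\label{Rf}
\chi\mathcal Rf(s)=\sum_{t\ge0}\Phi(t)\big(f(s+t)-f(s+t+1)\big)\le C\gep(1+s)^{\gep-1/4}.
\end{equation}
Since $\ga-1+\gep=-\ga$ and $u(g)^2\le Cg^{-\ga-1/4}$, we deduce that
\[
\cT_1\mathcal Rf(s)\le C\gep\sum_{g\ge1}g^{-\ga-1/4}(g+s)^{\ga-1}\le C\gep f(s).
\]
The last bound follows by treating $g\le s$ and $g>s$ separately. We choose $\ga_0$ so that $C\gep\le1/2$ here. Since $\sum_m(\cT_0+\cT_1)^m=\mathcal R\sum_m(\cT_1\mathcal R)^m$ and $\ind_{[0,2N]}\le(2N+1)^{1/4}f$, we obtain
\[
H\le2(2N+1)^{1/4}\,\mathcal Rf .
\]
By \eqref{Rf}, $\chi H(N)\le CN^\gep$ and $\kappa H(0)\le CN^{1/4}$. Inserting this in \eqref{third},
\[
\bbE[V_N^3]\le1+CN^{2\ga-1+\gep}+CN^{3\ga-7/4}\le C .
\]

\medskip

\emph{Part (c).} Let $\go_1$ equal $\sqrt{(1-\gd)/\gd}$ with probability $\gd$, and $-\sqrt{\gd/(1-\gd)}$ otherwise. Then $\eta_1=\sqrt\chi\,\go_1$, and $\chi(\gb)\to(1-\gd)/\gd$ as $\gb\to\infty$. So $\gb_2<\infty$ for small $\gd$. Fix $q\in(p,2)$, so that $\sum_gu(g)^q<\infty$. By \eqref{incr}, $Y_n=u(n)+\sum_{m=1}^{n-1}\eta_mY_mu(n-m)$, and \eqref{vbe} gives
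\[
\|Y_n\|_q\le1+\Big(2\,\bbE|\eta_1|^q\sum_{g\ge1}u(g)^q\Big)^{1/q}\max_{m<n}\|Y_m\|_q .
\]
At $\gb_2$ we have $\bbE|\eta_1|^q=G^{-q/2}\bbE|\go_1|^q$, which tends to $0$ with $\gd$. For small $\gd$, the coefficient of the maximum is thus less than $1$ at $\gb_2$, hence also at some $\gb>\gb_2$. For this $\gb$, $Z_n=\xi_nY_n$ is bounded in $\mathbb L^q$, and Lemma \ref{basic}(b) gives $\gb\le\gb_c$. \qed

\end{document}
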